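\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Conjugacy of minimal subshifts and growth of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a countable group. Gao, Jackson and Seward asked for the Borel complexity of topological conjugacy on the free minimal subshifts over $G$. The main theorem shows that the answer depends on the growth of $G$. If all finitely generated subgroups have subexponential growth, then conjugacy of minimal subshifts is not a universal countable Borel equivalence relation. In particular, it is not universal for $G=\Z$. If $G$ is non-amenable, or some subgroup maps densely into a non-unimodular locally compact group, then conjugacy is universal, already for free minimal subshifts with two colors. These two cases cover all countable linear groups and all countable virtually solvable groups. Both proofs count the colorings of finite clusters, following an idea that \'Alvarez L\'opez and Barral Lij\'o used to construct limit aperiodic and repetitive colorings of graphs.
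\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Complexity of conjugacy}

Let $G$ be a countable group. It acts on the colorings $\omega\colon G\to\N$ by $(g\omega)(h)=\omega(g^{-1}h)$. A \emph{subshift} is a nonempty closed invariant subset of $[q]^G$ for some $q$, where $[q]=\{0,\dots,q-1\}$. Two subshifts are \emph{conjugate}, written $Y\cong Y'$, if there is an equivariant homeomorphism between them. Conjugacy is a Borel equivalence relation with countable classes.

Given two such relations $E$ and $E'$, a Borel map $f$ is a \emph{homomorphism} if $x\,E\,y$ implies $f(x)\,E'\,f(y)$, and a \emph{reduction} if the converse also holds. A countable Borel equivalence relation is \emph{universal} if all the others reduce to it. The orbit relation $E_\infty$ of the free group $\F_2$ on $[2]^{\F_2}$ is universal \cite{DJK}. The relation $E_0$ of eventual equality of binary sequences is far from universal. For general subshifts, the complexity of conjugacy is known.

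\begin{thm}[Clemens \cite{Clemens} for $G=\Z$; Gao-Jackson-Seward \cite{GJS16}]
Let $G$ be countably infinite. If $G$ is locally finite, then conjugacy of subshifts of $[2]^G$ is bireducible with $E_0$. Otherwise it is universal, even on the subshifts where $G$ acts freely.
\end{thm}

Let $\MM(G)$ be the space of minimal subshifts, with any finite number of colors. Let $\FF(G)\subset\MM(G)$ consist of the minimal subshifts of $[2]^G$ on which the action is free. For these there is a lower bound.

\begin{thm}[Gao-Jackson-Seward \cite{GJS16}]
If $G$ is countably infinite, then $E_0$ reduces to conjugacy on $\FF(G)$.
\end{thm}

Gao, Jackson and Seward asked for the complexity of conjugacy on free minimal subshifts \cite{GJS16}. The best known case of their question is whether conjugacy of minimal subshifts over $\Z$ is universal. Later progress concerns Toeplitz subshifts. Over $\Z$, their conjugacy relation is not smooth (Thomas \cite{Thomas}), it is amenable on those with separated holes (Sabok-Tsankov \cite{ST}), and it is hyperfinite on those with growing blocks (Kaya \cite{Kaya}). Over a residually finite non-amenable group it is not amenable \cite{ST}. As far as we know, universality on minimal subshifts had not been proved for any group, and had been excluded only for locally finite groups.

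\subsection{Repetitive and aperiodic colorings}\label{ss: source}

Free minimal subshifts are the orbit closures of the repetitive, strongly aperiodic colorings of $G$ (Section~\ref{ss: colorings}). Such colorings exist on every countable group \cite{GJS09}. \'Alvarez L\'opez and Barral Lij\'o \cite{AB} proved a version for graphs: an infinite connected graph of maximum degree $\Delta$ has a limit aperiodic coloring with $\Delta$ colors, which can be chosen repetitive if the graph is repetitive.

They do not consider classification, and we use their method rather than their theorem. A finite cluster has a number of rigid colorings that is exponential in its size, and this can be made to exceed the number of things that the cluster has to tell apart. So, for every $n$, an auxiliary coloring $\chi_n$ that separates nearby points can be written into the clusters of level $n$ with a fixed set of colors. All these levels are then read back from disks of controlled radius.

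\subsection{Main theorem}

Give $[2]^{\F_2}$ the uniform product measure.

\begin{thm}\label{t: main}
Let $G$ be a countable group.
\begin{enumerate}[(i)]
\item\label{i: small} Suppose that every finitely generated subgroup of $G$ has subexponential growth. Then there is no countable-to-one Borel homomorphism from the restriction of $E_\infty$ to a conull Borel set into conjugacy on $\MM(G)$. Hence conjugacy on $\MM(G)$, and on $\FF(G)$, is not universal.
\item\label{i: large} Suppose that $G$ is non-amenable, or that some subgroup of $G$ has a homomorphism with dense image to a non-unimodular locally compact group. Then conjugacy on $\FF(G)$ is universal.
\end{enumerate}
\end{thm}

\begin{cor}
Conjugacy of minimal subshifts over $\Z$, or over $\Z^d$, is not a universal countable Borel equivalence relation.
\end{cor}

The free part of $[2]^{\F_2}$ is conull, so in case~\ref{i: small} not even all treeable relations reduce to conjugacy. Case~\ref{i: large} includes amenable groups such as the lamplighter group and $BS(1,2)$.

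Two questions are left open. The theorem does not cover the amenable groups of exponential growth that fail the hypothesis of~\ref{i: large}. For $G=\Z$, it does not decide whether conjugacy on $\MM(\Z)$ is hyperfinite.

\subsection{An idea of the proof}

For~\ref{i: small}, the counting of Section~\ref{ss: source} is used as an obstruction. Let $f$ be a reduction of $E_\infty$, and let $\omega\in f(x)$. By repetitivity, a bounded piece of $\omega$ shows all the small patterns of $f(x)$. For most $x$, these patterns, with a bounded amount of extra data, determine both the color $x(1)$ and the codes that convert $f(x)$ into the subshifts of the neighbors of $x$. We apply these codes to $\omega$ and repeat. In this way a disk of radius $O(r)$ in $\omega$ determines $x$ on a binary tree of depth $r$. If the growth is subexponential, the disk has too few colorings for that. Hjorth's proof that the same shift does not reduce to a profinite action \cite{Hjorth} is a precedent for obstructions of this kind.

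For~\ref{i: large} there is enough room, and we use it. We cover $G$ densely with copies of a rooted tree, and write the same coloring $d$ of the tree on all of them. This gives a free minimal subshift $Y_d$. Two colors are enough because every symbol is replaced with a rigid coloring of a cluster. Then we write on level $n$ of the tree a coloring $\chi_n$ that separates nearby points of the orbit of $x$. Each color is represented by a random word of length $2^n$, far too long to be guessed by a conjugacy. This last step combines the scheme of \cite{AB} with a diagonalization by counting like the one of Marks \cite{Marks}.

\subsection{Applications}

\subsubsection{Linear and solvable groups}

\begin{cor}
Let $G$ be a countable group that is linear or virtually solvable. Then conjugacy on $\FF(G)$ is universal if and only if some finitely generated subgroup of $G$ is not virtually nilpotent.
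\end{cor}

\begin{proof}
Virtually nilpotent groups have polynomial growth, so Theorem~\ref{t: main}~\ref{i: small} gives one implication. For the other, the Tits alternative \cite{Tits} and the non-amenable case let us assume that $G$ contains a finitely generated solvable group that is not virtually nilpotent. By a theorem of Groves \cite{Groves} (see also \cite{Breuillard}), such a group has a finite index subgroup that maps onto a subgroup $\Gamma$ of the affine group of a field, with $\Gamma$ not virtually nilpotent.

Since $\Gamma$ is finitely generated and not virtually abelian, it contains a translation by some $b\neq0$, and an element whose multiplier $\lambda$ has infinite order. These two elements generate $\Z[\lambda^{\pm1}]b\rtimes\Z$. The field generated by $\lambda$ and $b$ embeds in a local field with $|\lambda|\ne1$ \cite[Lemma~4.1]{Tits}, and we may assume $|\lambda|<1$. Let $N$ be the closure of $\Z[\lambda^{\pm1}]b$ there. It is not discrete, and the powers of $\lambda$ shrink its unit ball to the null set $\{0\}$. So $N\rtimes\Z$ is not unimodular, and Theorem~\ref{t: main}~\ref{i: large} applies.
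\end{proof}

\subsubsection{Toeplitz subshifts and full groups}

Toeplitz subshifts are minimal, so their conjugacy relation over $\Z$ is not universal. Two subshifts over $\Z$ are \emph{flip conjugate} if one is conjugate to the other or to its mirror image. For infinite minimal subshifts, this means that their topological full groups are isomorphic \cite{GPS}. Remark~\ref{r: flip} gives the following.

\begin{cor}\label{c: flip}
Flip conjugacy on $\MM(\Z)$ is not universal.
\end{cor}

\section{Preliminaries on colorings and Borel relations}

\subsection{Colorings}\label{ss: colorings}

Let $K,F\subset G$ be finite. A set $D\subset G$ is \emph{$K$-dense} if it meets $gK$ for all $g\in G$. It is \emph{$K$-separated} if $p^{-1}p'\notin K$ for all distinct $p,p'\in D$. We write $K^n$ for the $n$-fold product set, with $K^0=\{1\}$.

The \emph{$F$-pattern} of a coloring $\omega$ at $g$ is the map $h\mapsto\omega(gh)$ on $F$. Let $\LL_F(Y)$ be the finite set of $F$-patterns of the elements of a subshift $Y$. The maps $\LL_F$ determine $Y$ and generate the standard Borel structure on the space of subshifts.

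A coloring is \emph{repetitive} if, for every $F$, its $F$-pattern at $1$ occurs on a $K$-dense set for some finite $K$. With finitely many colors, this means that its orbit closure is minimal. If $O$ is a nonempty open subset of a compact minimal $G$-space, then finitely many translates of $O$ cover the space. So there is a finite $K$ such that
\begin{equation}\label{e: returns}
\{\,g\in G\mid g^{-1}y\in O\,\}\ \text{is $K$-dense for every point $y$}\;.
\end{equation}

A coloring $\omega$ is \emph{strongly aperiodic} if $G$ acts freely on its orbit closure. This holds if every $s\ne1$ has a finite set $T\subset G$ such that
\begin{equation}\label{e: aperiodic}
\forall g\in G\ \ \exists t\in T\quad\omega(gst)\ne\omega(gt)\;.
\end{equation}

A \emph{code} with finite \emph{window} $R\subset G$ is a map $\varphi\colon\N^G\to\N^G$ of the form $\varphi(\omega)(g)=\Phi((\omega(gh))_{h\in R})$, where $\Phi\colon\N^R\to\N$ has finite support. There are countably many codes, and every continuous equivariant map between subshifts is the restriction of one. Finite sets of colors are identified with subsets of $\N$ when necessary.

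\subsection{Standard tools}

We use the following results.
\begin{itemize}
\item If $f$ is a countable-to-one Borel map between standard Borel spaces, then $(f,i)$ is injective for some Borel function $i$ with values in $\N$ (Lusin-Novikov). A countable family of Borel sets that separates points generates the Borel $\sigma$-algebra. See \cite{Kechris}.
\item A Borel graph with degrees at most $\Delta$ has a proper Borel coloring with $\Delta+1$ colors \cite{KST}.
\item The local lemma \cite{AS}, extended by compactness. Consider countably many events $B_i$, each determined by finitely many members of a family of independent finite-valued variables. Suppose that there are $x_i\in(0,1)$ with $\Pr(B_i)\le x_i\prod(1-x_j)$, the product being over the $j\ne i$ such that $B_j$ shares a variable with $B_i$. Then some outcome avoids all the $B_i$.
\end{itemize}

\subsection{A refinement of the main theorem}

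Theorem~\ref{t: main} is a consequence of three more precise statements. Let $\mu$ be the uniform product measure on $[4]^{\F_3}$.

\begin{thm}\label{t: decoding}
Suppose that every finitely generated subgroup of $G$ has subexponential growth. Let $X\subset[4]^{\F_3}$ be an invariant conull Borel set. Let $f\colon X\to\MM(G)$ be a Borel map such that $f(\gamma x)$ is a factor of $f(x)$ for all $x\in X$ and $\gamma\in\F_3$. Then $f$ is not countable-to-one.
\end{thm}

Call a locally compact group $\Lambda$, with left Haar measure $\nu$, \emph{expanding} if its identity has a compact symmetric neighborhood $U$ such that
\begin{equation}\label{e: expanding}
\nu(MU)\ge2\nu(M)\quad\text{for all compact $M\subset\Lambda$}\;.
\end{equation}
Non-amenable discrete groups are expanding by F{\o}lner's criterion. Non-unimodular groups are expanding because some right translation multiplies $\nu$ by at least $2$.

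Let $W$ be the set of finite binary words, and $W_n$ the set of those of length at most $n$. It is a tree, with an oriented edge labeled $i$ from $w$ to $wi$. For colorings $d,d'$ of $W$, we say that $d'$ is \emph{locally derivable} from $d$ if, for some $R$, the color $d'(w)$ depends only on the isomorphism type of the pointed, $d$-colored, labeled disk of radius $R$ around $w$.

\begin{thm}\label{t: storage}
Suppose that some subgroup of $G$ has a homomorphism with dense image to an expanding group, and let $A$ be a finite set. There are a Borel map $d\mapsto Y_d$ from $A^W$ to $\FF(G)$, an integer $C\ge1$, and maps $\Psi_{j,n}\colon A^{W_{Cn}}\to A^{W_n}$ $(j,n\ge1)$, with these properties:
\begin{enumerate}[(i)]
\item\label{i: storage local} If $d$ and $d'$ are locally derivable from each other, then $Y_d\cong Y_{d'}$.
\item\label{i: storage use} If $Y_d\cong Y_{d'}$, then there is some $j$ such that
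\begin{equation}\label{e: use}
d'|_{W_n}=\Psi_{j,n}(d|_{W_{Cn}})\quad\text{for all large $n$}\;.
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{t: coding}
Let $|A|=11$. For any integer $C\ge1$ and any maps $\Psi_{j,n}\colon A^{W_{Cn}}\to A^{W_n}$, there is a Borel map $x\mapsto d_x$ from $[2]^{\F_2}$ to $A^W$ with these properties:
\begin{enumerate}[(i)]
\item\label{i: coding local} If $s$ is a free generator of $\F_2$ or the inverse of one, then $d_{sx}$ is locally derivable from $d_x$.
\item\label{i: coding rigid} If $d=d_x$ and $d'=d_{x'}$ satisfy~\eqref{e: use} for some $j$, then $x\,E_\infty\,x'$.
\end{enumerate}
\end{thm}

Let us deduce Theorem~\ref{t: main}. A subgroup of index two in $\F_2$ is isomorphic to $\F_3$, and its action on $[2]^{\F_2}$ is the shift on $[4]^{\F_3}$, with measure $\mu$. Every conull Borel set contains an invariant one, and reductions of $E_\infty$ are countable-to-one. So~\ref{i: small} follows from Theorem~\ref{t: decoding}. In case~\ref{i: large}, apply Theorem~\ref{t: storage} with $|A|=11$, and then Theorem~\ref{t: coding} with the resulting $C$ and $\Psi_{j,n}$. The map $x\mapsto Y_{d_x}$ reduces $E_\infty$ to conjugacy on $\FF(G)$.

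\section{Decoding a repetitive coloring}

This section proves Theorem~\ref{t: decoding}. Let $S$ consist of the three free generators of $\F_3$ and their inverses. We need a simple form of a known fact: invariant percolation of high density on a tree has branching clusters \cite{Haggstrom}.

\begin{lem}\label{l: core}
Every Borel set $X_1\subset X$ with $\mu(X_1)>5/6$ contains a Borel set $X_2$ of positive measure such that, for all $x\in X_2$, we have $sx\in X_2$ for at least three $s\in S$.
\end{lem}

\begin{proof}
For a Borel set $M$, let $\deg_M(x)=|\{\,s\in S\mid sx\in M\,\}|$ and $e(M)=\int_M\deg_M\,d\mu$. Then $e(X_1)\ge6(2\mu(X_1)-1)>4$. Let $M_0=X_1$, and obtain $M_{n+1}$ from $M_n$ by removing the points with $\deg_{M_n}\le2$. By invariance of $\mu$,
\[
e(M_n)-e(M_{n+1})\le2\int_{M_n\setminus M_{n+1}}\deg_{M_n}\,d\mu\le4\mu(M_n\setminus M_{n+1})\;.
\]
So $X_2=\bigcap_nM_n$ has $e(X_2)\ge e(X_1)-4>0$. For $x\in X_2$, we have $\deg_{M_n}(x)\ge3$ for all $n$, and hence $\deg_{X_2}(x)\ge3$.
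\end{proof}

Suppose that $f$ is as in Theorem~\ref{t: decoding} and is countable-to-one. Choose a Borel function $i\colon X\to\N$ such that $(f,i)$ is injective. For $s\in S$, let $\varphi_{s,x}$ be the first code, in a fixed enumeration, that maps $f(x)$ into $f(sx)$. The function
\[
\delta(x)=\big(x(1),(\varphi_{s,x},i(sx))_{s\in S}\big)
\]
is Borel and takes countably many values.

As $F$ increases to $G$, the countable partitions of $X$ defined by $x\mapsto(i(x),\LL_F(f(x)))$ become finer, and together they separate points. So they generate the Borel $\sigma$-algebra. Hence there are a finite $F\subset G$ and a function $\Theta$ such that
\begin{equation}\label{e: Theta}
\delta(x)=\Theta\big(i(x),\LL_F(f(x))\big)
\end{equation}
on a set of measure greater than $11/12$. We take $\Theta$ to be defined on all pairs formed by a natural number and a finite set of $F$-patterns, with values of the same form as those of $\delta$.

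For $q\in\N$ and a finite symmetric set $K\subset G$ containing $1$, let $X_1$ be the Borel set of points $x$ that satisfy~\eqref{e: Theta} and the following conditions:
\begin{enumerate}[(a)]
\item\label{i: bounded} $i(x)<q$ and $f(x)\subset[q]^G$.
\item\label{i: window} The codes $\varphi_{s,x}$ have windows contained in $K$.
\item\label{i: repetitive} For every $\omega\in f(x)$, the $F$-patterns of $\omega$ at the points $g$ with $gF\subset K$ form the whole of $\LL_F(f(x))$.
\end{enumerate}
Each $x$ satisfies these conditions when $q$ and $K$ are large enough. For~\ref{i: repetitive}, this follows from~\eqref{e: returns}, and it is the only use of minimality. Fix $q$ and $K$ with $\mu(X_1)>5/6$, and take $X_2\subset X_1$ as in Lemma~\ref{l: core}.

A \emph{state of order $m$} is a pair $(i,P)$ with $i\in\N$ and $P\colon K^m\to\N$. It is \emph{true for $x$} if $i=i(x)$ and $P=\omega|_{K^m}$ for some $\omega\in f(x)$. Given a state of order $m\ge1$, let $\LL$ be the set of $F$-patterns of $P$ at the points $g$ with $gF\subset K$, and write
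\[
\Theta(i,\LL)=\big(a,(\varphi_s,i_s)_{s\in S}\big)\;.
\]
The \emph{output} of the state is $a$. Its \emph{$s$-successor} is the state $(i_s,P_s)$ of order $m-1$, where $P_s$ is the result of applying $\varphi_s$ to $P$ if $\varphi_s$ has a window in $K$, and $P_s=0$ otherwise. These definitions do not refer to any point of $X$.

\begin{lem}\label{l: true}
If a state of order $m\ge1$ is true for $x\in X_1$, then its output is $x(1)$, and its $s$-successor is true for $sx$.
\end{lem}

\begin{proof}
By~\ref{i: repetitive}, $\LL=\LL_F(f(x))$. So $\Theta(i,\LL)=\delta(x)$ by~\eqref{e: Theta}. By~\ref{i: window}, $P_s$ is the restriction to $K^{m-1}$ of $\varphi_{s,x}(\omega)\in f(sx)$.
\end{proof}

Fix $r\ge1$ and a state $\sigma$ of order $r+1$. For a reduced word $\gamma=s_k\cdots s_1$ with $k\le r$, take successors along $s_1,\dots,s_k$, and let $\pi_\sigma(\gamma)$ be the output of the last state.

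A \emph{fork} is a set $T$ of reduced words of length at most $r$, obtained from the empty word by choosing, for each word $\gamma$ of length less than $r$ already obtained, exactly two reduced extensions $s\gamma$. A fork has $2^{r+1}-1$ elements, and there are at most $\binom62^{2^r-1}=15^{2^r-1}$ forks.

Let $x\in X_2$. By Lemma~\ref{l: core}, there is a fork $T$ with $\gamma x\in X_2$ for all $\gamma\in T$. Choose a state $\sigma$ of order $r+1$ that is true for $x$. By~\ref{i: bounded}, it belongs to a fixed set of $q^{1+|K^{r+1}|}$ states. By Lemma~\ref{l: true} and induction on the length,
\begin{equation}\label{e: prediction}
x(\gamma^{-1})=(\gamma x)(1)=\pi_\sigma(\gamma)\quad\text{for all $\gamma\in T$}\;.
\end{equation}
For fixed $\sigma$ and $T$, the set of points satisfying~\eqref{e: prediction} has measure $4^{-|T|}$. Therefore
\[
\mu(X_2)\le q^{1+|K^{r+1}|}\,15^{2^r-1}\,4^{-(2^{r+1}-1)}\le q^{1+|K^{r+1}|}\,(15/16)^{2^r-1}\;.
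\]
Since $K$ generates a group of subexponential growth, $|K^{r+1}|=o(2^r)$. Letting $r\to\infty$ gives $\mu(X_2)=0$. This contradiction proves Theorem~\ref{t: decoding}.

\begin{rem}\label{r: flip}
Only two features of codes were used. They form a countable family, and the restriction of $\varphi(\omega)$ to $K^{m-1}$ is determined by that of $\omega$ to $K^m$, for all $m$, once the symmetric set $K$ is large. For $G=\Z$, both remain true if we also allow codes composed with the reflection. This proves Corollary~\ref{c: flip}.
\end{rem}

\section{Construction of $N_v$}

From now on, $H$ is a subgroup of $G$, and $\rho\colon H\to\Lambda$ is a homomorphism with dense image to an expanding group. Let $\Sigma=\{0,1\}^2$, and let $\Sigma^*$ be the set of finite words over $\Sigma$, with empty word $\varnothing$. The set $N_v$ below will consist of the points of $G$ that play the role of the vertex $v$ of the tree $\Sigma^*$. Hall's theorem is used as in the usual construction of paradoxical decompositions.

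\begin{prop}\label{p: Nv}
There are a finite symmetric set $J\subset G$ containing $1$ and an integer $b$ with the following property. For every $r\ge1$, we have $|J^r|\ge2^r$, and there are pairwise disjoint sets $N_v\subset G$ $(v\in\Sigma^*)$ such that, with $K=J^{br}$:
\begin{enumerate}[(i)]
\item\label{i: Nv separated} $\bigcup_vN_v$ is $J^{4r}$-separated;
\item\label{i: Nv dense} $N_\varnothing$ is $K$-dense;
\item\label{i: Nv close} $N_v\subset N_{v\sigma}K$ and $N_{v\sigma}\subset N_vK$ for all $v\in\Sigma^*$ and $\sigma\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $U$ as in~\eqref{e: expanding}. By density and compactness, $U^2\subset\rho(J)U$ for some finite $J\subset H$. After discarding the elements that are not needed, $\rho(J)\subset U^3$. We then add $1$ and the inverses to $J$. By induction,
\begin{equation}\label{e: cover}
U^{k+1}\subset\rho(J^k)U\quad(k\ge0)\;.
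\end{equation}
Hence $2^k\nu(U)\le\nu(U^{k+1})\le|J^k|\,\nu(U)$, and so $|J^k|\ge2^k$.

Let $a=12r+1$ and $j=2a|J|+3$. Choose a maximal set $V\subset\Lambda$ such that the sets $yU^a$ ($y\in V$) are pairwise disjoint. Then $\Lambda=VU^{2a}$, and compact sets contain finitely many points of $V$. For a finite $M\subset V$, the set $MU^{a+j}$ has measure at least $2^j|M|\,\nu(U)$. It is covered by the sets $yU^{2a}$ with $y\in V\cap MU^{3a+j}$, each of measure at most $|J|^{2a}\nu(U)$. Thus
\[
|V\cap MU^{3a+j}|\ge2^j|J|^{-2a}|M|\ge5|M|\;.
\]
By Hall's theorem for families of finite sets, there is an injective map
\[
t\colon V\times(\Sigma\cup\{*\})\to V\quad\text{with}\quad t(y,\sigma)\in yU^{3a+j}\;.
\]
Put $V_\varnothing=t(V\times\{*\})$ and $V_{v\sigma}=t(V_v\times\{\sigma\})$. These sets are pairwise disjoint, by induction on the length of the words.

Let $D$ be a maximal $J^{4r}$-separated subset of $H$, and put $N_v=D\cap\rho^{-1}(V_vU^a)$. These sets are pairwise disjoint and satisfy~\ref{i: Nv separated}. Let $p\in H$ and $y\in V$ with $\rho(p)\in yU^{2a}$, and let $\sigma\in\Sigma\cup\{*\}$. By~\eqref{e: cover},
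\[
t(y,\sigma)\in\rho(p)U^{5a+j}\subset\rho(pJ^{5a+j})U\;.
\]
So some $p'\in pJ^{5a+j}$ has $\rho(p')\in t(y,\sigma)U$. By maximality of $D$, there is some $p''\in D\cap p'J^{4r}$, and $\rho(p'')\in t(y,\sigma)U^a$ because $\rho(J^{4r})\subset U^{12r}$. With $b=72+26|J|$, we have $5a+j+4r\le br$, and therefore $p''\in pK$.

For $\sigma=*$, this shows that $pK$ meets $N_\varnothing$ for all $p\in H$. For $\sigma\in\Sigma$ and $p\in N_v$, we can take $y\in V_v$, and it shows that $pK$ meets $N_{v\sigma}$.

Now replace every $N_v$ with $TN_v$, where $T$ is a set of representatives of the left cosets of $H$ in $G$. This gives~\ref{i: Nv separated},~\ref{i: Nv dense} and the first inclusion of~\ref{i: Nv close}. Finally, by induction on the length of $v$, replace $N_{v\sigma}$ with $N_{v\sigma}\cap N_vK$. This gives the second inclusion and preserves the other properties.
\end{proof}

\section{Clusters}

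The next lemma reduces the number of colors to two. It is the version for groups of the use of rigid colorings of clusters in \cite{AB}. The symbol $\square$ denotes a blank color, and the \emph{support} of a coloring is the set of its non-blank points.

\begin{lem}\label{l: clusters}
Let $F\subset G$ be a finite symmetric set containing $1$, and let $B$ be a finite set with
\begin{equation}\label{e: capacity}
|B|\,|F|\le2^{|F|}-|F|^2\,2^{|F|/2}\;.
\end{equation}
Then the space of colorings $G\to B\cup\{\square\}$ with $F^4$-separated support has a continuous equivariant injection into $[2]^G$.
\end{lem}

\begin{proof}
Call a nonempty $T\subset F$ \emph{rigid} if $gT\ne T$ for all $g\ne1$. If $gT=T$ with $g\ne1$, then $g\in F^2$, and $T$ is a union of $\langle g\rangle$-orbits of size at least two. So the number of rigid sets is at least the right-hand side of~\eqref{e: capacity}. A nonempty set has at most $|F|$ left translates inside $F$. Hence there are rigid sets $T_c$ ($c\in B$), none of them a left translate of another.

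Send $\omega$ to the indicator function of $\bigcup_ppT_{\omega(p)}$, where $p$ runs over the support. This map is continuous and equivariant. By separation, two points $g,g'$ of the union lie in the same set $pT_{\omega(p)}$ if and only if $g^{-1}g'\in F^2$. So the union determines these sets. Each of them determines $p$ and $\omega(p)$.
\end{proof}

Fix the finite set $A$ of Theorem~\ref{t: storage}. With $F=J^r$ and $K=J^{br}$, we will need at most $3|K|^5(1+6|A|)$ non-blank colors. This number is at most exponential in $r$, whereas $2^{|F|}\ge2^{2^r}$. Fix $r$ so large that~\eqref{e: capacity} holds for that many colors, and take the sets $N_v$ of Proposition~\ref{p: Nv}.

\section{Colorings}

\subsection{The coloring $\alpha$}

Freeness will come from a coloring supported on $N_\varnothing$. The argument adapts the one of Aubrun, Barbieri and Thomass\'e \cite{ABT}.

\begin{lem}\label{l: alpha}
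There is a strongly aperiodic coloring $\alpha\colon G\to\{0,1,2\}$ with $\alpha^{-1}(\{1,2\})=N_\varnothing$.
\end{lem}

\begin{proof}
Color the points of $N_\varnothing$ independently and uniformly with $1$ or $2$, and the other points with $0$. The group is infinite because $|J^k|\ge2^k$. Enumerate $G\setminus\{1\}$ as $s_1,s_2,\dots$, and let $M$ be a large multiple of $6$. Let $T_n$ be a union of $Mn$ pairwise disjoint left translates of $K$. Let $B_{n,g}$ be the event that $\alpha(gs_nt)=\alpha(gt)$ for all $t\in T_n$.

The set $gT_n$ contains at least $Mn$ points $p\in N_\varnothing$. At least $Mn/3$ of the pairs $\{p,gs_ng^{-1}p\}$ can be chosen pairwise disjoint, since each pair meets those of at most two other points. So $\Pr(B_{n,g})\le2^{-Mn/3}$.

The event $B_{n,g}$ depends only on the colors in $g(T_n\cup s_nT_n)$. For each $m$, it therefore shares variables with at most $4M^2mn|K|^2$ events $B_{m,h}$. Put $x_n=2^{-Mn/6}$, and take $M$ so large that $48M|K|^2\sum_mmx_m\le1$. Since $1-x\ge4^{-x}$ on $[0,1/2]$,
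\[
x_n\prod_m(1-x_m)^{4M^2mn|K|^2}\ge x_n\,2^{-Mn/6}=2^{-Mn/3}\;.
\]
By the local lemma, some $\alpha$ avoids all these events, which is~\eqref{e: aperiodic}.
\end{proof}

\subsection{The colorings $z$ and $\ell$}

For $p\in N_v$, choose \emph{pointers} $k_\sigma(p)\in K$ with $pk_\sigma(p)\in N_{v\sigma}$, for $\sigma\in\Sigma$. If $v\neq\varnothing$, choose also $k_-(p)\in K$ with $pk_-(p)\in N_{v^-}$, where $v^-$ is $v$ without its last letter. Put $k_-(p)=1$ if $v=\varnothing$. Define
\[
z(p)=\big(\alpha(p),(k_\sigma(p))_{\sigma\in\Sigma},k_-(p)\big)\;,\quad\ell(p)=v\;.
\]
Outside $\bigcup_vN_v$, put $z(p)=\square$ and $\ell(p)=\infty$. Thus $z$ has at most $3|K|^5$ non-blank colors. Call $p$ a \emph{root} if $z(p)$ is not blank and its first component is not $0$.

Give $\Sigma^*\cup\{\infty\}$ the topology of the one-point compactification. The orbit closure of $(z,\ell)$ is compact, and each of its elements has the following properties, because they are closed and invariant:
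\begin{enumerate}[(a)]
\item\label{i: z free} $z$ is strongly aperiodic, its support is $F^4$-separated, and the roots are $K$-dense.
\item\label{i: z root} $\ell(p)=\varnothing$ if and only if $p$ is a root.
\item\label{i: z pointers} If $\ell(p)=v\in\Sigma^*$, then $z(p)\ne\square$, and the pointers recorded in $z(p)$ lead to points with labels $v\sigma$ ($\sigma\in\Sigma$) and, when $v\ne\varnothing$, $v^-$.
\end{enumerate}
For strong aperiodicity, we use that $z$ determines $\alpha$ pointwise and that~\eqref{e: aperiodic} is a closed invariant condition.

\begin{lem}\label{l: repetitive}
Some element of this orbit closure is repetitive, as a coloring with a discrete countable set of colors.
\end{lem}

\begin{proof}
Let $Z$ be a minimal subset of the orbit closure. Let $O\subset Z$ be the open set where the function $(z,\ell)\mapsto\ell(1)$ is locally constant. It contains the open set $\{\ell(1)\ne\infty\}$ and the interior of its complement, so it is dense. By Baire's theorem, some point of $Z$ has its whole orbit in $O$. The points of $Z$ that agree exactly with it on a given finite subset of $G$ form a neighborhood of it. Now apply~\eqref{e: returns}.
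\end{proof}

From now on, $(z,\ell)$ denotes such an element. We next select a binary subtree of $\Sigma^*$ whose deep vertices do not occur near the identity of $G$. Let $R_1\subset R_2\subset\cdots$ exhaust $G$, with $|R_n|=n$. Put $Q_n=K^{n+1}R_n$, and choose an integer $C$ with $|Q_n|\le2^{(C-2)n}$ for all $n\ge1$.

A word in $\Sigma^*$ is a pair of binary words of equal length. Given an infinite binary sequence $\tau=\tau_1\tau_2\cdots$, define
\[
\lambda(p)=w\in W\quad\text{if}\quad\ell(p)=(w,\tau_1\cdots\tau_{|w|})\;,
\]
and leave $\lambda(p)$ undefined at all other points.

\begin{lem}\label{l: thin}
We can choose $\tau$ so that $\lambda(p)\in W_{Cn}$ whenever $p\in Q_n$ and $\lambda(p)$ is defined.
\end{lem}

\begin{proof}
Take $\tau$ uniformly at random. A given $p\in Q_n$ violates the condition with probability at most $2^{-Cn}$. So the total probability of failure is at most $\sum_{n\ge1}4^{-n}<1$.
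\end{proof}

\subsection{The colorings $\omega_d$}

We now prove Theorem~\ref{t: storage}. For $w\in W$, let $\epsilon(w)\in\{0,1,\varnothing\}$ be its last letter, if any. For $d\in A^W$, put
\[
\omega_d(p)=
\begin{cases}
\big(z(p),d(w),\epsilon(w),\tau_{|w|+1}\big)&\text{if $\lambda(p)=w$}\\
z(p)&\text{if $\lambda(p)$ is undefined}\;.
\end{cases}
\]
This uses at most $3|K|^5(1+6|A|)$ non-blank colors. Since $\omega_d(p)$ is a function of $(z(p),\ell(p))$, the coloring $\omega_d$ is repetitive. So its orbit closure $\Omega_d$ is minimal. It is free because it factors onto the orbit closure of $z$.

Let $Y_d\in\FF(G)$ be the image of $\Omega_d$ under the injection of Lemma~\ref{l: clusters}. Then $Y_d\cong\Omega_d$. The occurrence of a given pattern in $Y_d$ is an open condition on $d$, so $d\mapsto Y_d$ is Borel.

The following observation gives both properties of the theorem. If $\lambda(p)=w$, then the color $\omega_d(p)$ shows $d(w)$ and the last letter of $w$. By~\ref{i: z pointers}, it also shows elements of $K$ that lead from $p$ to points where $\lambda$ takes the values $w0$, $w1$ and, if $w\ne\varnothing$, $w^-$. For $wi$, we use the pointer $k_\sigma$ with $\sigma=(i,\tau_{|w|+1})$.

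Let us prove~\ref{i: storage local}. By the observation, the $K^R$-pattern of $\omega_d$ at $p$ determines the colored, labeled disk of radius $R$ around $\lambda(p)$. Suppose that $d'$ is locally derivable from $d$ with radius $R$. The colorings $\omega_d$ and $\omega_{d'}$ differ only in the components $d(w)$ and $d'(w)$. So that pattern determines $\omega_{d'}(p)$, and some code sends $\omega_d$ to $\omega_{d'}$. By symmetry, another code sends $\omega_{d'}$ to $\omega_d$. Their composites fix these two colorings, and hence their orbit closures pointwise. Thus $\Omega_d\cong\Omega_{d'}$.

Let us prove~\ref{i: storage use}. Every $\eta\in\Omega_{d'}$ agrees on $K^{n+1}$ with a translate of $\omega_{d'}$. Take the first root of $\eta$ in $K$, for a fixed ordering of $K$, and follow at most $n$ pointers. By~\ref{i: z root} and the observation, this reads $d'$ on all of $W_n$. So there is a map $\Delta_n$, independent of $d'$, such that
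\[
\Delta_n(\eta|_{K^{n+1}})=d'|_{W_n}\quad\text{for all $\eta\in\Omega_{d'}$}\;.
\]
Extend $\Delta_n$ arbitrarily to all $K^{n+1}$-patterns, and enumerate the codes as $\varphi_1,\varphi_2,\dots$. If $\varphi_j$ has a window in $R_n$, then $\varphi_j(\omega_d)|_{K^{n+1}}$ depends only on $\omega_d|_{Q_n}$. By Lemma~\ref{l: thin}, the latter depends only on $d|_{W_{Cn}}$. We can therefore define
\[
\Psi_{j,n}(d|_{W_{Cn}})=\Delta_n\big(\varphi_j(\omega_d)|_{K^{n+1}}\big)\;.
\]
For the finitely many other $n$, define $\Psi_{j,n}$ arbitrarily. If $Y_d\cong Y_{d'}$, then some $\varphi_j$ maps $\omega_d$ into $\Omega_{d'}$, and~\eqref{e: use} holds. This proves Theorem~\ref{t: storage}.

\subsection{The colorings $\chi_n$ and $d_x$}

It remains to prove Theorem~\ref{t: coding}. Now $S$ consists of the two free generators of $\F_2$ and their inverses, $X=[2]^{\F_2}$, and
\[
A=\{\diamond\}\cup\big((S\cup\{1\})\times\{0,1\}\big)\;.
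\]

The ball of radius $m$ in $\F_2$ has fewer than $2\cdot3^m$ elements. So there is a Borel coloring $\kappa_m\colon X\to[2\cdot3^m]$ such that $\kappa_m(x)\ne\kappa_m(\gamma x)$ whenever $|\gamma|\le m$ and $\gamma x\ne x$. Enumerate $\F_2$ as $h_1,h_2,\dots$, and put
\[
\chi_n(x)=\big(\kappa_m(x),x(h_m)\big)_{1\le m\le n}\in I_n:=\prod_{m=1}^n\big([2\cdot3^m]\times[2]\big)\;.
\]
Then $|I_n|\le12^{n^2}$, the coloring $\chi_n$ is a truncation of $\chi_{n+1}$, and the sequence of all $\chi_n$ separates the points of $X$.

For $n\ge1$, $\iota\in I_n$ and $u\in\{0,1\}^n$, choose a bit $c_n(\iota,u)$. These bits are taken independently and uniformly at random, and a suitable outcome is fixed below.

Let $k=12C$, and fix an injection $e\colon S\to\{0,1\}^k$. For $u\in\{0,1\}^n$ with $n\ge1$, and a reduced word $\gamma=s_1\cdots s_l\in\F_2$, let
\[
\langle u,\gamma\rangle=1^n\,0\,u\,e(s_1)\cdots e(s_l)\in W\;.
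\]
Different pairs give different words. Define
\begin{equation}\label{e: dx}
d_x(\langle u,\gamma\rangle)=\big(s_l,\,c_n(\chi_n(\gamma x),u)\big)\;,
\end{equation}
where $s_l$ means $1$ if $\gamma=1$, and put $d_x=\diamond$ on all other words. The map $x\mapsto d_x$ is Borel.

Let us prove~\ref{i: coding local}. The colorings $d_{sx}$ and $d_x$ have the same symbols $\diamond$ and the same first components. The bit of $d_{sx}$ at $\langle u,\gamma\rangle$ is the bit of $d_x$ at $\langle u,\gamma s\rangle$. This word is obtained from $\langle u,\gamma\rangle$ by deleting $k$ letters if the first component is $s^{-1}$, and by appending $e(s)$ otherwise. So $d_{sx}$ is locally derivable from $d_x$ with radius $k$.

Property~\ref{i: coding rigid} follows from the next lemma.

\begin{lem}\label{l: guess}
The bits $c_n(\iota,u)$ can be chosen so that the following holds. If $d_x$ and $d_{x'}$ satisfy~\eqref{e: use} for some $j$, then, for all large $n$, there is some $\gamma_n\in\F_2$ with $|\gamma_n|\le n/4$ and $\chi_n(\gamma_nx)=\chi_n(x')$.
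\end{lem}

\begin{proof}
A word $\langle u,\gamma\rangle$ of length at most $C(2n+1)\le3Cn$ has $|u|\le3Cn$ and $|\gamma|\le n/4$. Let $\xi$ be any map from the ball of radius $n/4$ in $\F_2$ to $I_{3Cn}$, and write $\xi_m(\gamma)\in I_m$ for the truncations of $\xi(\gamma)$. Define a coloring $d^\xi$ of $W_{C(2n+1)}$ like $d_x$, with $\xi_{|u|}(\gamma)$ in place of $\chi_{|u|}(\gamma x)$ in~\eqref{e: dx}.

Consider the triples $(j,\xi,\iota)$ where $j\le n$, and $\iota\in I_n$ is different from all the values $\xi_n(\gamma)$. Call such a triple \emph{bad} if
\[
\Psi_{j,2n+1}(d^\xi)(\langle u,1\rangle)=\big(1,c_n(\iota,u)\big)\quad\text{for all $u\in\{0,1\}^n$}\;.
\]
The coloring $d^\xi$ does not involve the $2^n$ bits $c_n(\iota,u)$. So a given triple is bad with probability at most $2^{-2^n}$. The number of triples is at most
\[
n\cdot12^{n^2}\cdot\big(12^{9C^2n^2}\big)^{2\cdot3^{n/4}}=2^{o(2^n)}\;,
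\]
because $3^{1/4}<2$. By the Borel-Cantelli lemma, we can fix the bits so that there are no bad triples for large $n$.

Now suppose that $d_x$ and $d_{x'}$ satisfy~\eqref{e: use} for some $j$, and let $n$ be large. Put $\xi(\gamma)=\chi_{3Cn}(\gamma x)$ and $\iota=\chi_n(x')$. Then $d^\xi$ is the restriction of $d_x$, and $\Psi_{j,2n+1}(d^\xi)$ is the restriction of $d_{x'}$. If $\iota$ were different from all the values $\xi_n(\gamma)=\chi_n(\gamma x)$, the triple $(j,\xi,\iota)$ would be bad.
\end{proof}

Take $x$, $x'$ and $\gamma_n$ as in Lemma~\ref{l: guess}. For large $n$, we have
\[
\chi_n(\gamma_{n+1}x)=\chi_n(x')=\chi_n(\gamma_nx)\;,\quad|\gamma_{n+1}\gamma_n^{-1}|\le n\;.
\]
Since $\chi_n$ includes $\kappa_n$, it follows that $\gamma_{n+1}x=\gamma_nx$. So the sequence $\gamma_nx$ is eventually equal to some point $y$ in the orbit of $x$. Then $\chi_n(y)=\chi_n(x')$ for all $n$, and hence $x'=y$. This proves Theorem~\ref{t: coding}, and completes the proof of Theorem~\ref{t: main}.

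\end{document}
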